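\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{strategy}[theorem]{Strategy}
\DeclareMathOperator{\CE}{CE}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
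\newcommand{\fu}{\mathfrak{u}}

\title[Morava stabilizer groups at large heights]{Universality and exceptional primes in the cohomology of the Morava stabilizer groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the reduced cohomology of every finite simplicial complex occurs as a graded piece of the mod $p$ cohomology of a strict Morava stabilizer group. The height $n$ is polynomial in the size of the complex, and one construction works for all $p>n^3$. Consequently the height $n$ cohomology does not become independent of the prime until $p$ is exponentially large in $n$: there is a $c>0$ such that, for large $n$, the rank exceeds its generic value at \emph{every} prime between $n^3$ and $e^{cn}$. We also show that the generic Betti numbers are $\#\mathrm{P}$-hard to compute, and that Salch's conjectured formula for the rank fails at every height $n\geq 700$.
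\end{abstract}
\maketitle
\tableofcontents

\section{Introduction.}

This paper is about the mod $p$ cohomology of the height $n$ strict Morava stabilizer group scheme, for $p$ large compared with $n$. At the heights where this cohomology has been calculated, namely $n\leq 4$, one table of Betti numbers serves for all primes $p>n+1$. Salch conjectured in~\cite{Sa16} that, at every height, the total rank is the same for all $p>n+1$ and is given by a simple generating function. We show that large heights behave quite differently. The cohomology of any finite simplicial complex appears as one graded piece. Each prime from $n^3$ up to an exponential bound has a table of its own. The table shared by the sufficiently large primes is hard to compute, and its total rank is larger than conjectured.

Here is the object in question. Let $S(n)$ be the Morava stabilizer algebra, that is, the Hopf algebra of functions on the strict automorphism group scheme of the height $n$ Honda formal group over $\F_p$. Its cohomology $H^{s,t}(S(n))$ has a cohomological degree $s$ and an internal degree $t\in\Z/2(p^n-1)$. After extending scalars to $\F_{p^n}$, it is the continuous cohomology of the Sylow pro-$p$ subgroup of the Morava stabilizer group. Topologists want to know it for two main reasons.
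\begin{itemize}
\item Bockstein spectral sequences lead from it to the $n$th layer of the chromatic spectral sequence~\cite{Ra86}, and to the $E_2$-term of the descent spectral sequence for the $K(n)$-local sphere~\cite{DH}.
\item For large $p$ it is one period of the homotopy of the $K(n)$-local Smith--Toda complex $V(n-1)$, whenever that complex exists. The preprints \cite{OA} and \cite{An} construct such complexes beyond height four.
\end{itemize}

Ravenel~\cite{Ra77} computed $H^*(S(n))$ for $n\leq 3$ and $p>n+1$, and the case $n=4$ was announced in~\cite{Sa16}. The ranks are $2$, $12$, $152$ and $3440$. At arbitrary heights, the part in internal degree zero is known: it has the rank $2^n$ of the cohomology of $U(n)$, by work of Kang and Salch~\cite{KS} for $p\gg n$ and of Dotto and Le Hung~\cite{DL} for $p>n+1$. For the rest, Salch~\cite{Sa23} proved that, for fixed $n$ and all sufficiently large $p$, the ring $H^*(S(n))$ is the mod $p$ cohomology of an explicit differential graded ring $\K(n)$, the integral form of Ravenel's Lie algebra model.

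We write
\[ R_n(p)=\dim_{\F_p}H^*(S(n)),\qquad R_n=\dim_{\Q}H^*(\K(n)\otimes\Q),\]
so that $R_n(p)=R_n$ for all but finitely many $p$. The ring $\K(n)$ is graded by a \emph{Ravenel degree} $r$ and by a \emph{weight} $\lambda=(\lambda_0,\dots,\lambda_{n-1})$. The first corresponds to Ravenel's filtration of $H^*(S(n))$, whose graded pieces we denote by $\gr_r$. The second corresponds to the internal degree
\[ t_\lambda(p)=2(\lambda_0+\lambda_1p+\dots+\lambda_{n-1}p^{n-1}).\]
This is how the tables at different primes are compared with one another.

Our method is to design a degree $(r,\lambda)$ in which $\K(n)$ has prescribed cohomology. There are three steps, collected in Strategy~\ref{strategy}.
\begin{description}
\item[From $\K(n)$ to Hessenberg Lie algebras] We call a quotient of the strictly triangular matrices by an ideal spanned by matrix units a Hessenberg Lie algebra. Each one, of matrix size at most $n$, appears in $\K(n)$ as the top part for a suitable grading.
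\item[From Hessenberg to layered Lie algebras] By adding auxiliary rows and columns, we create coefficient modules which agree with induced modules in a range of weights. Shapiro's lemma then cuts a triangular algebra into commuting blocks.
\item[From layered Lie algebras to graphs] With such blocks we build a Lie algebra whose homology in one weight is that of the independence complex of a given finite subset of the square grid. Up to a shift of degree, these realize the homology of all finite complexes.
\end{description}

Carrying out these steps, we get the following.

\begin{mainthm}\label{thm A}
There is a constant $C_0$ with the following property. Let $X$ be a simplicial complex with $N$ simplices, or a flag complex with $N$ vertices, and let $n\geq C_0N^4$. Then there are $s_0$, $r$ and $\lambda$ such that
\[ \gr_r H^{s_0+i,\,t_\lambda(p)}(S(n))\cong \widetilde{H}^i(X;\F_p)\]
for all $i\in\Z$ and all primes $p>n^3$.
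\end{mainthm}

For Moore spaces the height can be taken to be linear in the size of $X$, and this has the following consequence.

\begin{mainthm}\label{thm B}
There is a constant $c>0$ such that the following hold for all sufficiently large $n$.
\begin{enumerate}
\item For each integer $2\leq m\leq e^{cn}$ there is a degree $(s,r,\lambda)$ such that, for primes $p>n^3$, the group $\gr_rH^{s,t_\lambda(p)}(S(n))$ is nonzero if and only if $p$ divides $m$.
\item Every prime $p$ with $n^3<p\leq e^{cn}$ satisfies $R_n(p)\geq R_n+e^{0.19n^2}$.
\item Some prime $p$ with $n^3<p<e^{n^2}$ satisfies $R_n(p)=R_n$.
\end{enumerate}
\end{mainthm}

So no polynomial lower bound on $p$ makes the cohomology independent of $p$. Part (3) shows that the range in part (2) cannot be extended to $e^{n^2}$.

One might still hope that the conjecture of~\cite{Sa16} is right for the sufficiently large primes, or that some other efficient formula describes the Betti numbers there.

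\begin{mainthm}\label{thm C}
Let $\gamma=\frac{2}{3\pi}(1-3^{-2}+5^{-2}-\cdots)=0.19437\ldots$.
\begin{enumerate}
\item For $n\geq 2$ and $p>n^3$ we have $2^{-n/2}e^{\gamma n^2}\leq R_n\leq R_n(p)\leq 2^{n^2}$.
\item For every $n\geq 700$ and every $p>n^3$, the rank $R_n(p)$ is strictly larger than the rank conjectured in~\cite{Sa16}.
\item It is $\#\mathrm{P}$-hard to compute, from $(s,r,\lambda)$, the common dimension of $\gr_rH^{s,t_\lambda(p)}(S(n))$ at all sufficiently large primes.
\end{enumerate}
\end{mainthm}

These results carry over to the homotopy groups of $K(n)$-local Smith--Toda complexes; see Corollary~\ref{smith-toda}. We prove nothing about primes $p\leq n^3$, and we do not locate the first height at which the conjecture fails.

Theorem~\ref{thm B} is an analogue of Williamson's torsion explosion in modular representation theory~\cite{Wi}, which suggested the question, though the proofs are unrelated. By contrast, the torsion primes in the homology of the Lie ring of \emph{all} strictly triangular $n\times n$ matrices are just those up to $n-2$; see~\cite{LV}. Our vanishing arguments use the Casimir operator in the manner of Kostant~\cite{Ko} and Casselman--Osborne~\cite{CO}. The universality of independence complexes of planar graphs is due to Skwarski (see~\cite{Ba}). We need a quantitative version inside the square grid, which we deduce from moves of Engstr\"om~\cite{En}, Csorba~\cite{Cs} and Okura~\cite{Ok}. The lower bound in Theorem~\ref{thm C} uses the Euler characteristic method of Deninger and Singhof~\cite{DS}, applied to a product studied by Sudler~\cite{Su}.

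\begin{convention}
Throughout, $n\geq 2$ and $k$ is a field. We call $k$ \emph{$n$-large} if its characteristic is zero or greater than $n^3$. For chain complexes over $k$, we write $A\simeq B$ if they have isomorphic homology, and $B[s]$ for $B$ with degrees raised by $s$. We write $A\sim B$ if $A\simeq B[s]$ for some $s$. None of the shifts below depends on $k$. Graphs are finite and simple.
\end{convention}

\section{Setting up the reductions.}

\begin{definition}
Let $\K(n)$ be the exterior algebra over $\Z$ on generators $h_{i,j}$ of cohomological degree one, for $1\leq i\leq n$ and $j\in\Z/n$, with differential
\[ d(h_{i,j})=\sum_{a=1}^{i-1}h_{a,j}h_{i-a,j+a}.\]
The generator $h_{i,j}$ has \emph{Ravenel degree} $i$ and \emph{weight} $\epsilon_{j+i}-\epsilon_j$, where the $\epsilon_j$ are the standard basis vectors of $\Z^{\Z/n}$. The differential preserves both. We write $H^{s,r,\lambda}(n;k)$ for the part of $H^s(\K(n)\otimes k)$ of Ravenel degree $r$ and weight $\lambda$. We only consider weights $\lambda$ which occur in $\K(n)$. These satisfy $|\lambda_j|\leq n-1$.
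\end{definition}

Thus $\K(n)\otimes\F_p$ is the DGA called $\K(n,n)$ in~\cite{Sa16}. One can picture $h_{i,j}$ as the interval $[j,j+i]$, taken up to translation by $n$. The differential breaks an interval in two in all possible ways.

\begin{theorem}{\bf (Ravenel.)}\label{ravenel}
Let $p>n+1$. Then $S(n)=\F_p[t_1,t_2,\dots]/(t_i^{p^n}-t_i)$, and
\[ \Delta(t_i)=\sum_{a=0}^it_a\otimes t_{i-a}^{p^a}\quad\text{for } i\leq n.\]
There are integers $d_{n,i}$, with $d_{n,i}=i$ for $i\leq n$ and $d_{n,i}\geq p$ for $i>n$, with the following property. Give the basis monomial $\prod_{i\geq 1,\,0\leq j<n}(t_i^{p^j})^{a_{ij}}$, where $0\leq a_{ij}<p$, the filtration $\sum a_{ij}d_{n,i}$. This is an increasing filtration of Hopf algebras, and the cohomology of its associated graded is $H^*(\K(n)\otimes\F_p)$, with $h_{i,j}$ in filtration $i$ and internal degree $2(p^i-1)p^j$.
\end{theorem}
\begin{proof}
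See section 6.3 of~\cite{Ra86}, or the summary in section 2 of~\cite{Sa23}.
\end{proof}

We need the collapse theorem of~\cite{Sa23} with some polynomial bound on $p$. The following crude bound is enough.

\begin{prop}\label{collapse}
If $p>n^3$, then $\gr_rH^{s,t_\lambda(p)}(S(n))\cong H^{s,r,\lambda}(n;\F_p)$ for all $s,r,\lambda$, and $R_n(p)=\dim H^*(\K(n)\otimes\F_p)$.
\end{prop}
\begin{proof}
The largest Ravenel degree in $\K(n)$ is $D=n^2(n+1)/2$, which is less than $p$. A basis monomial of filtration $e\leq D$ involves only $t_1,\dots,t_n$. Expand its coproduct by the formula in Theorem~\ref{ravenel}. Each tensor factor is a product of fewer than $p$ of the elements $t_i^{p^j}$, so it is a basis monomial, and each term has total filtration exactly $e$. Hence the part of the cobar complex in filtration at most $D$ is isomorphic to its associated graded. The $E_1$-term of the spectral sequence of the filtration lies in this range, so it consists of permanent cycles.

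It remains to see that $\lambda$ is determined by $t_\lambda(p)$ modulo $2(p^n-1)$. A difference $\beta$ of two weights has $|\beta_j|\leq 2n-2<p-1$. So $|\sum\beta_jp^j|<p^n-1$, and this sum vanishes only if $\beta=0$.
\end{proof}

Let $\phi:\Z\to\mathbb{R}$ be a function such that $\phi(x+n)-\phi(x)$ is constant. Give $h_{i,j}$ the \emph{$\phi$-degree} $\phi(j+i)-\phi(j)$. Since $\phi$ is the sum of a linear function and a periodic function, the $\phi$-degree of a monomial depends only on its Ravenel degree and its weight. In particular $d$ preserves $\phi$-degree, and the generators of nonzero $\phi$-degree generate a differential ideal. Let $\K_\phi$ be the quotient by this ideal, and let $\omega$ be the product of the generators of positive $\phi$-degree.

\begin{lemma}\label{face}
The map $\xi\mapsto\xi\omega$ is an isomorphism of complexes, shifting degrees, from $\K_\phi$ onto the summand of $\K(n)$ of maximal $\phi$-degree.
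\end{lemma}
\begin{proof}
A monomial has maximal $\phi$-degree exactly when it is the product of $\omega$ with generators of $\phi$-degree zero, so the map is bijective. A monomial in $d\omega$ would be $\omega$ times one more generator, and would have the same Ravenel degree as $\omega$. Hence $d\omega=0$. Finally, suppose $h_{i,j}$ has $\phi$-degree zero. In each term of $dh_{i,j}$, either both factors have $\phi$-degree zero, or one has positive $\phi$-degree. Multiplication by $\omega$ kills the terms of the second kind.
\end{proof}

\begin{corollary}\label{product}
If $n=a+b$, then a shift of $\K(a)\otimes\K(b)$ is a direct summand of the complex $\K(n)$.
\end{corollary}
\begin{proof}
Let $\phi$ be $1$ on $a$ of the residue classes modulo $n$, and $0$ on the others. The generators of $\K_\phi$ are the intervals with both ends in the same level set of $\phi$. Identify each level set with $\Z$, preserving order. Translation by $n$ becomes translation by $a$ on one and by $b$ on the other, so $\K_\phi\cong\K(a)\otimes\K(b)$.
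\end{proof}

Other choices of $\phi$ give a larger supply of Lie algebras.

\begin{definition}
Let $P$ be a finite totally ordered set. Let $e_{ij}\in\mathfrak{gl}(k^P)$ be the matrix unit sending the $i$th basis vector to the $j$th. It has weight $\epsilon_j-\epsilon_i\in\Z^P$. An \emph{arc} is a pair $(i,j)$ with $i<j$, and we identify it with $e_{ij}$. The arcs span a Lie algebra $\fn(P)$, with $[e_{jl},e_{ij}]=e_{il}$.
\begin{itemize}
\item A set $E$ of arcs is \emph{Hessenberg} if $(i,j)\in E$ and $i\leq i'<j'\leq j$ imply $(i',j')\in E$. The arcs outside $E$ then span an ideal of $\fn(P)$. The quotient $\fh(E)$ is a \emph{Hessenberg Lie algebra} on $|P|$ points.
\item A \emph{staircase} between totally ordered sets $Z$ and $Z'$ is a subset $F\subseteq Z\times Z'$ such that $(i,j)\in F$, $i'\geq i$ and $j'\leq j$ imply $(i',j')\in F$.
\item Suppose $P$ is divided into consecutive intervals $Z_1,\dots,Z_\ell$, called \emph{layers}, and each layer into intervals called \emph{blocks}. Let $F_q\subseteq Z_q\times Z_{q+1}$ be staircases. The $F_q$, together with all arcs inside layers, form a Hessenberg set $E$. The associated \emph{layered Lie algebra} is the subalgebra of $\fh(E)$ spanned by the $F_q$ and the arcs inside blocks.
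\end{itemize}
We write $\CE(\fg;M)=\Lambda\fg\otimes M$ for the Chevalley--Eilenberg chain complex, and $\CE(\fg)$ when $M=k$. A subscript $\nu\in\Z^P$ denotes the summand of weight $\nu$.
\end{definition}

In a layered Lie algebra, the staircases span an abelian ideal, on which the product of the algebras $\fn(B)$ over the blocks $B$ acts.

\begin{prop}\label{hessenberg}
Let $\fh$ be a Hessenberg Lie algebra on at most $n$ points, and let $\nu$ be a weight occurring in $\CE(\fh)$. Then there are $s_0,r,\lambda$ such that, over every field $k$, the group $H^{s_0+s,r,\lambda}(n;k)$ is dual to $H_s(\fh)_\nu$ for all $s$.
\end{prop}
\begin{proof}
Write $\fh=\fh(E)$ and $P=\{1,\dots,m\}$. We first choose real numbers $x_1<\dots<x_m$, with distinct fractional parts, such that an arc $(i,j)$ is in $E$ if and only if $x_j-x_i<1$. This is the classical unit interval representation of Scott and Suppes~\cite{SS}, and it is constructed inductively. If no arc of $E$ ends at $j$, take $x_j>x_{j-1}+1$. Otherwise let $i$ be least with $(i,j)\in E$, and take
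\[ \max(x_{j-1},\,x_{i-1}+1)<x_j<x_i+1,\]
where $x_0=-\infty$. This interval is nonempty, because $i=j-1$ or $(i,j-1)\in E$.

Let $u_i$ be $n\lfloor x_i\rfloor$ plus the number of $x_j$ whose fractional part is smaller than that of $x_i$. Then $u_1<\dots<u_m$ are distinct modulo $n$, and an arc $(i,j)$ is in $E$ if and only if $u_j-u_i<n$. Put $\phi(u_i+an)=a$ for $a\in\Z$. For each remaining residue $0\leq j<n$, put $\phi(j+an)=a+(j+1)/(n+1)$.

The generators of $\phi$-degree zero are the intervals $[u_i,u_j]$ with $(i,j)\in E$. So $\K_\phi\otimes k$ is the complex dual to $\CE(\fh)$. The monomials dual to those of weight $\nu$ are exactly the monomials of $\K_\phi$ of weight $\sum\nu_i\epsilon_{u_i}$, and they all have Ravenel degree $\sum\nu_iu_i$. By Lemma~\ref{face}, their products with $\omega$ span the whole of $\K(n)$ in one degree $(r,\lambda)$.
\end{proof}

Our next aim is to extend this to layered Lie algebras. For $\lambda\in\Z^P$ put
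\[ \Omega(\lambda)=\sum_i\lambda_i^2+\sum_{i<j}(\lambda_i-\lambda_j).\]
We take the dominant weights to be the weakly decreasing ones, so $\fn(P)$ acts by lowering operators.

\begin{lemma}{\bf (Kostant, Casselman--Osborne.)}\label{casimir}
Let $L$ be a simple rational $GL(k^P)$-module of highest weight $\mu$. If $\Omega(\lambda)\neq\Omega(\mu)$ in $k$, then $\CE(\fn(P);L)_\lambda$ is acyclic.
\end{lemma}
\begin{proof}
The central element
\[ \sum_{i,j}e_{ij}e_{ji}=\sum_ie_{ii}^2+\sum_{i<j}(e_{ii}-e_{jj})+2\sum_{i<j}e_{ij}e_{ji}\]
of $U(\mathfrak{gl}(k^P))$ acts on $L$ by $\Omega(\mu)$. It therefore acts on a free resolution of $L$ by a map homotopic to $\Omega(\mu)$. The $\fn(P)$-coinvariants of this resolution compute $H_*(\fn(P);L)$, and the last sum acts as zero on them. So the same element acts on $H_*(\fn(P);L)_\lambda$ by $\Omega(\lambda)$.
\end{proof}

The next lemma cuts one layer into blocks. Let $I$ and $Y$ be totally ordered sets with at most $n$ elements each. Let $Y$ be divided into blocks, and let $\fm\subseteq\fn(Y)$ be spanned by the arcs inside blocks. A \emph{cut point} is the last element of a block other than the last block. For $\beta\in\Z^Y$ put $\sigma_i(\beta)=\sum_{j\leq i}\beta_j$.

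Fix an integer $\delta\geq 1$. Let $\mu\in\Z^Y$ be the partition which is constant on blocks, is zero on the last block, and drops by $\delta$ after each cut point. Assume that its entries are at most $|I|$. For a partition $\pi$ with entries at most $|I|$ and conjugate partition $\pi'$, put
\[ \kappa(\pi)=(-\pi'_{|I|},\dots,-\pi'_1)\in\Z^I.\]

\begin{lemma}\label{cut}
Let $k$ be $n$-large. Let $M$ be a finite-dimensional complex of weight-graded $\fn(Y)$-modules, and let $\nu\in\Z^Y$. Suppose that $\sigma_i(\beta-\nu)\leq\delta$ for every weight $\beta$ of $M$ and every cut point $i$. Then
\[ \CE\bigl(\fn(I)\times\fn(Y);\,\Lambda\Hom(k^I,k^Y)\otimes M\bigr)_{\kappa(\mu)+\mu+\nu}\simeq\CE(\fm;M)_\nu[\,|\mu|\,],\]
where $\Hom(k^I,k^Y)$ is placed in homological degree one.
\end{lemma}
\begin{proof}
Only the exterior power of degree $|\mu|$ contributes, and $|\mu|\leq n^2$. The characteristic is zero or larger than $|\mu|$, so polynomial representations of this degree are semisimple, and the simple modules $L_\pi$ have the same characters as in characteristic zero~\cite{Gr}. The dual Cauchy formula gives
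\[ \Lambda^{|\mu|}\Hom(k^I,k^Y)\cong\bigoplus_\pi L_{\pi'}(k^I)^*\otimes L_\pi(k^Y).\]
Here $\pi$ runs over the partitions of $|\mu|$ with at most $|Y|$ parts, each at most $|I|$. The module $L_{\pi'}(k^I)^*$ has highest weight $\kappa(\pi)$.

Consider $\CE(\fn(I);L_{\pi'}(k^I)^*)_{\kappa(\mu)}$. For $\pi=\mu$ this is the highest weight line. If $\pi\neq\mu$ and the complex is nonzero, then $\kappa(\pi)-\kappa(\mu)$ is a nonzero sum of positive roots. With $\rho=(|I|-1,\dots,1,0)$, we then have
\begin{align*}
\Omega(\kappa(\pi))-\Omega(\kappa(\mu))&=\|\kappa(\pi)+\rho\|^2-\|\kappa(\mu)+\rho\|^2\\
&=\langle\kappa(\pi)-\kappa(\mu),\,\kappa(\pi)+\kappa(\mu)+2\rho\rangle>0.
\end{align*}
This integer is at most $n^3$, since the entries of $\kappa(\pi)+\rho$ lie in $[-n,n]$. So the complex is acyclic, by Lemma~\ref{casimir}. Writing $L=L_\mu(k^Y)$, we have reduced the left side of the claim to $\CE(\fn(Y);L\otimes M)_{\mu+\nu}[\,|\mu|\,]$.

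The highest weight vector of $L$ is killed by $\fm$, because $\mu$ is constant on blocks. It generates $L$ under $\fn(Y)$, because divided powers of order greater than $|\mu|$ act as zero. So there is a surjection
\[ \widetilde L=U(\fn(Y))\otimes_{U(\fm)}k_\mu\longrightarrow L,\]
where $k_\mu$ is the trivial module placed in weight $\mu$. In characteristic zero its kernel is generated by the vectors $e_{i,i+1}^{\delta+1}\otimes 1$, for $i$ a cut point; see Theorem 21.4 of~\cite{Hu}. The characters of $\widetilde L$ and $L$ do not depend on $k$. Hence, over any $n$-large field, each weight $\mu+\theta$ of the kernel satisfies $\sigma_i(\theta)\leq-\delta-1$ for some cut point $i$.

Every $\sigma_i$ is nonpositive on the weights of $\Lambda\fn(Y)$. By the hypothesis on $M$, the kernel therefore contributes no chains of total weight $\mu+\nu$, and we may replace $L$ by $\widetilde L$. Now $\widetilde L\otimes M$ is induced from the complex of $\fm$-modules $k_\mu\otimes M$, and Shapiro's lemma finishes the proof.
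\end{proof}

\begin{prop}\label{layered}
Let $\fa$ be a layered Lie algebra with layers $Z_1,\dots,Z_\ell$, and let $\nu$ be a weight occurring in $\CE(\fa)$. Let $D$ be a positive integer such that, for all $q$,
\[ |Z_q|\leq D,\qquad \sum_{i\in Z_q}|\nu_i|\leq D,\qquad \Bigl|\sum_{i\in Z_1\cup\dots\cup Z_q}\nu_i\Bigr|\leq D.\]
Let $n\geq 3\ell D^2$. Then there are a Hessenberg Lie algebra $\fh$ on at most $n$ points, and a weight $\tilde\nu$ occurring in $\CE(\fh)$, such that $\CE(\fh)_{\tilde\nu}\sim\CE(\fa)_\nu$ over every $n$-large field.
\end{prop}
\begin{proof}
Take new ordered sets $I_0,\dots,I_{\ell-1}$ with $2D^2$ elements each, and put $Z_0=I_\ell=F_0=\emptyset$. Let $Y_q$ be $Z_q$ followed by $I_q$. There are at most $3\ell D^2$ points in all. The set $F_q\cup(I_q\times Y_{q+1})$ is a staircase between $Y_q$ and $Y_{q+1}$.

For $0\leq q\leq\ell$, let $\fg_q$ be the layered Lie algebra with layers
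\[ Z_1,\dots,Z_{q-1},\,Y_q,\,Y_{q+1},\dots,Y_\ell\]
and with the restrictions of these staircases. Its blocks are the given blocks of $Z_1,\dots,Z_q$, the set $I_q$, and the whole layers $Y_{q+1},\dots,Y_\ell$. Thus $\fg_0$ is Hessenberg and $\fg_\ell=\fa$.

To pass from $\fg_{q-1}$ to $\fg_q$, we use Lemma~\ref{cut} with $I=I_{q-1}$, with $Y=Y_q$ divided as in $\fg_q$, and with $\delta=2D$. The cut points lie in $Z_q$, so the corresponding partition $\mu^{(q)}$ has entries at most $2D^2=|I|$, as required. Put
\[ \nu^{(q)}=\nu+\sum_{a>q}\bigl(\kappa(\mu^{(a)})+\mu^{(a)}\bigr).\]
This is a weight for $\fg_q$, and it agrees with $\nu$ on $Z_1,\dots,Z_q$.

Let $\fr$ be spanned by the arcs of $\fg_{q-1}$ which neither start in $I$ nor lie inside $Y$. No arc of $\fg_{q-1}$ enters $I$ from outside, so
\[ \fg_{q-1}=(\fn(I)\times\fn(Y))\ltimes(\Hom(k^I,k^Y)\times\fr),\qquad \fg_q=\fm\ltimes\fr.\]
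Let $M$ be the summand of $\CE(\fr)$ whose weight agrees with $\nu^{(q)}$ outside $Y$. In each monomial of $M$, the number of arcs entering $Y$ is minus the sum of $\nu$ over $Z_1\cup\dots\cup Z_{q-1}$, which is at most $D$. So $\sigma_i(\beta)\leq D$ for each $Y$-weight $\beta$ of $M$. Also $-\sigma_i(\nu^{(q)}|_Y)\leq D$ at each cut point. Lemma~\ref{cut} now gives
\[ \CE(\fg_{q-1})_{\nu^{(q-1)}}\sim\CE(\fg_q)_{\nu^{(q)}}.\]
If the right side is a nonzero complex then so is the left, since $\kappa(\mu^{(q)})+\mu^{(q)}$ is a weight of $\Lambda\Hom(k^I,k^Y)$. So we may take $\fh=\fg_0$ and $\tilde\nu=\nu^{(0)}$.
\end{proof}

For a graph $G$, let $\Ind(G)$ be the simplicial complex of independent sets of vertices. Let $C(G)$ be its augmented chain complex over $k$, with an independent set $S$ in degree $|S|$. Thus $H_{i+1}C(G)=\widetilde H_i(\Ind(G);k)$. We regard a finite subset of $\Z^2$ as a graph by joining the points at distance one.

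\begin{strategy}\label{strategy}
To find the cohomology of $\Ind(G)$ in that of $S(n)$:
\begin{enumerate}
\item Find $\Gamma\subset\Z^2$ with $C(\Gamma)\sim C(G)$.
\item Find a layered Lie algebra $\fa$ and a weight $\nu$ with $\CE(\fa)_\nu\sim C(\Gamma)$.
\item Apply Propositions~\ref{layered}, \ref{hessenberg} and~\ref{collapse}, in that order.
\end{enumerate}
\end{strategy}

\section{Running the reductions for an arbitrary graph.}

\subsection{The homology of the layered Lie algebra $\fa(\Gamma)$.}

Let $\Gamma\subset\Z^2$ be finite, and let $\Gamma_q$ be the set of its points with $x+y=q$. After a translation, assume that $\Gamma=\Gamma_1\cup\dots\cup\Gamma_\ell$.

\begin{definition}
The layered Lie algebra $\fa(\Gamma)$ has layers $U_1,T_1,U_2,\dots,T_\ell,U_{\ell+1}$, as follows.
\begin{itemize}
\item The layer $U_q$ is a single block. It is a copy of the ordered set of numbers $x-y\pm\frac12$, for $(x,y)\in\Gamma_{q-1}\cup\Gamma_q$. For $v=(x,y)\in\Gamma_q$, we write $a_v<b_v$ for the elements $x-y\pm\frac12$ of $U_q$, and $a'_v<b'_v$ for the same numbers in $U_{q+1}$.
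\item The layer $T_q$ has one block $T_v=\{0_v<1_v<2_v\}$ for each $v\in\Gamma_q$. These blocks are ordered by the value of $x-y$.
\item For $v\in\Gamma_q$, $u\in U_q$ and $u'\in U_{q+1}$, the staircases contain the arcs
\[\begin{array}{lll}
(u,0_v)\text{ if }u\geq a_v,\quad & (u,1_v)\text{ if }u\geq b_v,\quad & (u,2_v)\text{ if }u>b_v,\\[2pt]
(0_v,u')\text{ if }u'<a'_v,\quad & (1_v,u')\text{ if }u'\leq a'_v,\quad & (2_v,u')\text{ if }u'\leq b'_v.
\end{array}\]
\end{itemize}
We put $\nu=\sum_{v\in\Gamma}(\epsilon_{2_v}-\epsilon_{0_v}+\epsilon_{b'_v}-\epsilon_{a_v})$.
\end{definition}

These are staircases because, if $v$ precedes $w$ in $\Gamma_q$, then $b_v<a_w$ and $b'_v<a'_w$.

\begin{observation}\label{adjacent}
The arcs $y_v=e_{a_vb_v}$ and $y'_v=e_{a'_vb'_v}$ are all distinct, and each joins two consecutive points. The only pairs among them which share an endpoint are the pairs $y'_v,y_w$ in which $v\in\Gamma_q$ and $w\in\Gamma_{q+1}$ are adjacent in $\Gamma$.
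\end{observation}

\begin{prop}\label{grid algebra}
The weight $\nu$ occurs in $\CE(\fa(\Gamma))$. If $|U_q|\leq n$ for all $q$, and $k$ is $n$-large, then $\CE(\fa(\Gamma))_\nu\simeq C(\Gamma)[5|\Gamma|]$.
\end{prop}
\begin{proof}
Put $\fu=\prod_q\fn(U_q)$. When one point $v$ is under discussion, we drop it from the subscripts and write $\theta=\epsilon_2-\epsilon_0\in\Z^{T}$. We will use the values
\begin{equation}\label{casimir values}
\Omega(\theta)=-2,\qquad \Omega(\theta\pm\epsilon_j)=-1\ \ (j=0,1,2),\qquad \Omega(\epsilon_0)=\Omega(-\epsilon_2)=3.
\end{equation}

\emph{Step 1: one arc enters and one arc leaves each $T_v$.}
Let $A_v$ and $B_v$ be the spans of the staircase arcs entering and leaving $T_v$. The differential preserves the number of factors from each $A_v$ and from each $B_v$. In weight $\nu$ these two numbers have a common value $m_v$, because $\nu$ sums to zero on $T_v$. Summing $\nu$ over the layers up to $U_q$ shows that $\sum_{v\in\Gamma_q}m_v=|\Gamma_q|$.

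A summand in which some $m_v$ is zero has $\CE(\fn(T_v))_\theta$ as a tensor factor. It is acyclic by Lemma~\ref{casimir} and~\eqref{casimir values}. In the only remaining summand every $m_v$ is $1$. Therefore
\[ \CE(\fa(\Gamma))_\nu\simeq\CE\Bigl(\fu;\bigotimes_vW_v\Bigr)_\nu[2|\Gamma|],\]
where $W_v$ is the part of $\CE(\fn(T_v);A_v\otimes B_v)$ whose weight on $T_v$ is $\theta$. Each $W_v$ is a complex of $\fu$-modules.

\emph{Step 2: a small model for $W_v$.}
As a complex, $W$ is the direct sum of the subcomplexes $W(u,u')$ spanned by the monomials $\xi\otimes e_{ui}\otimes e_{ju'}$ with $u$ and $u'$ fixed. It has no monomials with $u<a$ or $u'>b'$.

If $u>b$, the arcs from $u$ to $T$ span the standard representation $k^T$. Filtering the other tensor factor by lines, we see that $W(u,u')$ is built from the complexes $\CE(\fn(T);k^T)_{\theta+\epsilon_j}$. These are acyclic by Lemma~\ref{casimir} and~\eqref{casimir values}. If $u'<a'$, the arcs from $T$ to $u'$ span the dual representation, and $W(u,u')$ is acyclic for the same reason.

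The action of $\fu$ decreases $u$ and increases $u'$. So the four summands with $u\in\{a,b\}$ and $u'\in\{a',b'\}$ form a subcomplex of $\fu$-modules, quasi-isomorphic to $W$. Its monomials are the following.
\[\begin{array}{llll}
(i,j)\quad & \xi & u & u'\\ \hline
(0,2) & e_{01}e_{12}e_{02} & a\text{ or }b\quad & a'\text{ or }b'\\
(1,2) & e_{12}e_{02} & b & a'\text{ or }b'\\
(0,1) & e_{01}e_{02} & a\text{ or }b & a'\\
(1,1) & e_{01}e_{12}\text{ or }e_{02}\quad & b & a'
\end{array}\]
All arcs of $\fu$ other than $y$ and $y'$ act on it as zero. The two monomials in the last row span an acyclic subcomplex, which is killed by $y$ and $y'$. Let $M$ be the quotient by this subcomplex.

Let $f,g,g'$ be the monomials in the first three rows with $(u,u')=(b,a')$. In $df$, the action of $e_{01}$ on $e_{b0}$ contributes $\pm g$, the action of $e_{12}$ on $e_{2a'}$ contributes $\pm g'$, and the other terms vanish. Put $R=k[y,y']/(y^2,y'^2)$. After adjusting signs, $M$ is the complex
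\[ R\,f\longrightarrow (R/y)\,g\oplus(R/y')\,g',\qquad df=g+g',\]
in degrees $3$ and $2$. We replace each $W_v$ by $M_v$.

\emph{Step 3: the layers $U_q$.}
The weight $\nu$ is the sum of the weights of all the $f_v$, $y_v$ and $y'_v$. So, in a monomial of weight $\nu$ in $\Lambda\fu\otimes\bigotimes M_v$, the factor in $\Lambda\fu$ has the weight $\beta_S$ of some subset $S$ of $\{y_v,y'_v:v\in\Gamma\}$.

Let $e(S)$ be the number of pairs in $S$ which share an endpoint, and call $S$ \emph{sparse} if $e(S)=0$. If $S$ is sparse, then $\CE(\fu)_{\beta_S}$ is the line spanned by the product of the elements of $S$. If not, then the part $S_q$ of $S$ in some layer $U_q$ has $0<e(S_q)<n$. A direct calculation gives $\Omega(\beta_{S_q})=-2e(S_q)$. So $\CE(\fu)_{\beta_S}$ is acyclic, by Lemma~\ref{casimir}.

The terms with $S$ sparse form a subcomplex $\mathcal{D}$. The quotient by $\mathcal{D}$ is acyclic, as one sees by filtering by $|S|$.

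\emph{Step 4: the homology of $\mathcal{D}$.}
Write $\eta,\eta'$ for $y,y'$ regarded as exterior generators. Up to signs, $\mathcal{D}$ has the following description. Form the Koszul complex $\Lambda(\eta,\eta')\otimes M$, with $d\eta=y$ and $d\eta'=y'$. Let $Q_v$ be its subcomplex with basis
\[ yy'f;\qquad \eta y'f,\ \eta y'g;\qquad \eta'yf,\ \eta'yg';\qquad \eta\eta'f,\ \eta\eta'g,\ \eta\eta'g'.\]
Then $\mathcal{D}\subseteq\bigotimes_vQ_v$ is spanned by the monomials whose set of exterior generators is sparse. In $Q_v$, put
\[ x_v=yy'f,\qquad z_v=\eta y'f-\eta\eta'g.\]
Then $dz_v=x_v$ and $dx_v=0$. Note that $\prod x_v$ is a monomial of weight $\nu$, which proves the first assertion.

By Observation~\ref{adjacent}, a subset $J\subseteq\Gamma$ is independent if and only if $\{y_v,y'_v:v\in J\}$ is sparse. So the products
\[ z_J=\prod_{v\in J}z_v\prod_{v\notin J}x_v,\qquad J\text{ independent},\]
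span a subcomplex of $\mathcal{D}$ isomorphic to $C(\Gamma)[3|\Gamma|]$.

Filter $\mathcal{D}$ by the number of exterior generators. The associated graded of $Q_v$ is the sum of the four groups of basis elements displayed above. The second and third are acyclic. The first and fourth have one-dimensional homology, spanned by the leading terms of $x_v$ and $z_v$. Hence the leading terms of the $z_J$ are a basis for the homology of the associated graded of $\mathcal{D}$, and the inclusion of their span is a quasi-isomorphism.
\end{proof}

\subsection{The independence complexes of subsets of the grid.}

Write $N(v)$ for the set of neighbors of a vertex $v$, and $N[v]=N(v)\cup\{v\}$. We have
\[ C(G\sqcup H)=C(G)\otimes C(H),\qquad C(G)/C(G-v)\cong C(G-N[v])[1].\]
In particular, $C(G)$ is acyclic if $G$ has an isolated vertex. Two standard moves follow.
\begin{description}
\item[Folding~\cite{En}] If $u\neq v$ and $N(u)\subseteq N(v)$, then $C(G-v)\to C(G)$ is a quasi-isomorphism.
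\item[Pruning at $u$] If $N(u)=\{v\}$, then $C(G)\simeq C(G-N[v])[1]$.
\end{description}
By pruning, the complex of a path with $m$ vertices is acyclic if $m\equiv 1$ modulo $3$, and has one-dimensional homology otherwise.

\begin{lemma}\label{gadget}
Let $H$ be an induced subgraph of $G$, and let $G'$ be obtained from $G-H$ by adding edges. For an independent set $S$ of $G-H$, let $H_S$ be $H$ with the neighbors of $S$ removed. Suppose that $C(H_S)\to C(H)$ is a quasi-isomorphism when $S$ is independent in $G'$, and that $C(H_S)$ is acyclic otherwise. Then $C(G)\simeq C(G')\otimes C(H)$.
\end{lemma}
\begin{proof}
The independent sets of $G$ whose part $S$ outside $H$ is independent in $G'$ span a subcomplex of both sides. Filtering by $|S|$ shows that both inclusions are quasi-isomorphisms.
\end{proof}

The next two lemmas are homological forms of moves of Csorba~\cite{Cs} and Okura~\cite{Ok}. We include proofs of the versions we need.

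\begin{lemma}\label{contract}
Let $u,x,y,v$ be a path in $G$, where $x$ and $y$ have degree two, and $u$ and $v$ are distinct and nonadjacent. Let $G'$ be obtained by contracting this path to one vertex $w$. Then $C(G)\simeq C(G')[1]$.
\end{lemma}
\begin{proof}
For $\sigma$ not containing $w$, the formulas
\[ \sigma\mapsto(y-x)\sigma,\qquad w\sigma\mapsto(uv-uy+vx)\sigma\]
define a chain map $C(G')[1]\to C(G)$. Filter by the number of vertices other than $x$ and $y$, counting $w$ twice. In the associated graded of $C(G)$, the sets containing exactly one of $u,v$ span an acyclic summand. The homology of the rest has as a basis the leading terms $(y-x)\sigma$ and $uv\sigma$.
\end{proof}

\begin{lemma}\label{crossing}
Let $G$ contain the grid $H$ with $3\times 4$ vertices as an induced subgraph. Suppose that the only edges leaving $H$ join its four corners to four distinct vertices, one for each corner. Let $G'$ be obtained from $G-H$ by joining the two pairs of these vertices which belong to diagonally opposite corners. Then $C(G)\simeq C(G')[3]$.
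\end{lemma}
\begin{proof}
Call the rows of $H$ $a_1,\dots,a_4$, then $b_1,\dots,b_4$, then $c_1,\dots,c_4$. Let $A$ be a set of corners. We check the hypotheses of Lemma~\ref{gadget}.

Suppose that $A$ contains two opposite corners, say $a_1$ and $c_4$. If $A$ contains all four, then pruning $H-A$ at $b_1$ isolates $b_4$. Otherwise we may assume by symmetry that $c_1\notin A$. Fold away $b_2$, using $N(c_1)\subseteq N(b_2)$. Pruning at $b_1$ and then at $c_3$ isolates $a_2$. In both cases $C(H-A)$ is acyclic.

Suppose that $A$ contains no two opposite corners. We remove its elements one at a time. By symmetry, to see that $C(H-A)\to C(H)$ is a quasi-isomorphism, it suffices to show that $C(H-A'-N[a_1])$ is acyclic for $A'=\emptyset$, $\{a_4\}$ and $\{c_1\}$. In the first two cases, pruning at $c_1$ and then at $c_4$ isolates $a_3$. In the third case $N(c_2)\subseteq N(b_3)$, and folding away $b_3$ leaves a path with seven vertices.

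Finally, pruning $H-\{a_1,c_1\}$ at $b_1$ leaves a path with five vertices. So $C(H)\simeq k[3]$.
\end{proof}

Write $|G|$ for the number of vertices of $G$. We say that $G$ has \emph{bandwidth at most $w$} if its vertices can be numbered $1,\dots,|G|$ so that the numbers of adjacent vertices differ by at most $w$.

\begin{prop}\label{layout}
If $G$ has bandwidth at most $w$, where $1\leq w\leq|G|$, then $C(G)\sim C(\Gamma)$ for some $\Gamma\subset\Z^2$ contained in a rectangle of width $O(w)$ and height $O(w|G|)$.
\end{prop}
\begin{proof}
Represent the vertex $i$ by the vertical segment
\[ \{i\bmod(w+2)\}\times[\,2iw,\ 2(i+w+1)w\,].\]
These segments are disjoint. Represent an edge $\{i,j\}$, with $i<j$, by the horizontal segment at height $2(jw+j-i)-1$ which joins the segments of $i$ and $j$. These heights are odd and distinct, so any other intersection is a transverse crossing at an interior point of both segments. We have drawn, with crossings, a graph $G_1$ whose vertices are the endpoints of the segments. Contracting the vertical edges of $G_1$ gives $G$.

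Dilate the drawing by a factor of $30$, and take the lattice points on it. We obtain $\Gamma$ by two kinds of modification.

First, at each crossing, use coordinates centered at the crossing. Replace the points with $|x|,|y|\leq 6$ by the grid $\{0,1,2,3\}\times\{0,1,2\}$ and the four paths
\begin{gather*}
(-1,0),(-2,0),\dots,(-6,0);\qquad (4,2),(5,2),(5,1),(5,0),(6,0);\\
(0,3),(0,4),\dots,(0,6);\qquad (3,-1),(3,-2),(2,-2),(1,-2),(0,-2),\dots,(0,-6).
\end{gather*}
The western and eastern paths are attached to opposite corners, and so are the northern and southern paths. Applying Lemma~\ref{crossing} at every crossing thus produces a subdivision $G_2$ of $G_1$.

Second, we adjust lengths. On a straight path, replacing $(x,0)$ by the three points $(x-1,1),(x,1),(x+1,1)$ adds two to the length. Each edge of $G_1$ contains a dilated unit segment, and there is room for such detours at distances $12$ and $18$ along it. Using at most two detours on each edge, we arrange that in $G_2$ the vertical edges of $G_1$ become paths of length $0$ modulo $3$, and the horizontal edges become paths of length $1$ modulo $3$.

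Mark the first edge of each horizontal path in $G_2$. The unmarked edges form a forest whose contraction is $G$, and we contract them three at a time along each path. Since $G$ is simple, every cycle has at least three marked edges, at every stage. So Lemma~\ref{contract} applies to each contraction, and $C(\Gamma)\sim C(G_2)\sim C(G)$.
\end{proof}

\subsection{The cohomology of finite complexes, and of Moore spaces.}

\begin{theorem}\label{universality}
There is a constant $C_0$ with the following property. Let $G$ have bandwidth at most $w$, where $1\leq w\leq |G|$, and let $n\geq C_0w^3|G|$. Then there are $s_0,r,\lambda$ such that
\[ H^{s_0+i,r,\lambda}(n;k)\cong\widetilde H^i(\Ind(G);k)\]
for all $i$ and all $n$-large fields $k$. Given $G$ with its numbering, one can compute $s_0,r,\lambda$ in time polynomial in $n$.
\end{theorem}
\begin{proof}
Take $\Gamma$ as in Proposition~\ref{layout}. It lies on $\ell=O(w|G|)$ consecutive antidiagonals, with at most $b=O(w)$ points on each. The Lie algebra $\fa(\Gamma)$ has $2\ell+1$ layers, and it satisfies the hypotheses of Proposition~\ref{layered} with $D=4b$. So Propositions~\ref{grid algebra}, \ref{layered} and~\ref{hessenberg} apply as soon as $n\geq 48(2\ell+1)b^2$, and this bound is $O(w^3|G|)$. All the constructions and shifts are explicit. In Proposition~\ref{hessenberg}, the $x_i$ can be taken to be dyadic rationals with polynomially many digits.
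\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm A}]
A flag complex is the independence complex of the complement of its $1$-skeleton. The barycentric subdivision of a complex with $N$ simplices is a flag complex with $N$ vertices. Apply Theorem~\ref{universality} with $w=|G|=N$, and then Proposition~\ref{collapse}.
\end{proof}

To reach exponentially large primes we need graphs of bounded bandwidth.

\begin{prop}\label{moore}
For each $m\geq 2$ there is a graph $G$, with $O(\log m)$ vertices and bandwidth $O(1)$, such that over every field $C(G)\sim(k\xrightarrow{\,m\,}k)$.
\end{prop}
\begin{proof}
Let $m_1,\dots,m_\ell$ be the binary digits of $m$, starting with the most significant. Take a path with vertices $o_0,\dots,o_\ell$, and attach loops $g_i$ and $h_i$ at each $o_i$. Using the edge $o_{i-1}o_i$ to move base points, attach $2$-cells imposing the relations
\[ h_0=1,\qquad g_i=g_{i-1},\quad h_i=h_{i-1}^2g_{i-1}^{m_i}\quad(1\leq i\leq\ell),\qquad h_\ell=1.\]
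Call the result $X$. Then $H_1(X;\Z)=\Z/m$. There are as many relations as generators, so $H_2(X;\Z)=0$.

Each $2$-cell is attached along a loop of bounded length, near at most two consecutive $o_i$. Triangulate each cell with boundedly many simplices, and subdivide barycentrically. This makes $X$ a flag complex whose vertices are partitioned into levels $V_1,\dots,V_L$ of bounded size, with $L=\ell+1$, such that each edge lies within two consecutive levels. Write $X=\Ind(G')$. The graph $G'$ joins any two vertices whose levels differ by at least two, and we must get rid of these long edges.

Let $H$ be the path with vertices $1,\dots,3L+6$. Form $G$ from $G'\sqcup H$ by deleting the long edges, and joining each vertex of $V_i$ to the vertices $3i$ and $3i+4$ of $H$. Then $G$ has $O(\log m)$ vertices and bounded bandwidth. We apply Lemma~\ref{gadget}. An independent set $S$ of $G-H$ is independent in $G'$ if and only if it lies in some $V_i\cup V_{i+1}$.

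If it does, then its neighbors in $H$ lie in
\[ A=\{3,6,\dots,3i+3\}\cup\{3i+4,3i+7,\dots,3L+4\}.\]
Both $H$ and $H_S$ are reduced to $H-A$ by folds, working inward from the two ends of the path. So $C(H_S)\to C(H)$ is a quasi-isomorphism.

If it does not, then $S$ meets $V_i$ and $V_j$ for some $j\geq i+2$, and the vertices $3i+4<3j$ are both missing from $H_S$. Every missing vertex is $0$ or $1$ modulo $3$. So some missing vertex which is $1$ modulo $3$ is followed by a next missing vertex which is $0$ modulo $3$. Between them lies a component of $H_S$ which is a path whose number of vertices is $1$ modulo $3$. So $C(H_S)$ is acyclic.

Therefore $C(G)\simeq C(G')\otimes C(H)\sim C(G')$.
\end{proof}

\section{What happens at large heights?}

We first recall the conjecture from section 4 of~\cite{Sa16}. Define numbers $a_n$ by
\[ A(t)=\sum_{n\geq 0}\frac{a_n}{n!}t^n,\qquad A(t)=\sum_{m\geq 0}\frac{t^m}{m!}\prod_{i=1}^mA(it).\]
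The sequence begins $1,1,3,19,215$. The conjecture is that $R_n(p)=2^na_n$ for all $p>n+1$.

We will use repeatedly that a finite complex of finitely generated free abelian groups has, in each degree, at least as much cohomology over $\F_p$ as over $\Q$.

\begin{proof}[Proof of Theorem~\ref{thm C}]
(1) The inequalities $R_n\leq R_n(p)\leq 2^{n^2}$ follow from Proposition~\ref{collapse}. Taking the Euler characteristic of $\K(n)$ in each Ravenel degree gives
\[ \sum_{s,r,\lambda}(-1)^sz^r\dim H^{s,r,\lambda}(n;\Q)=\prod_{j=1}^n(1-z^j)^n.\]
So $R_n\geq\prod_j|1-z^j|^n$ whenever $|z|=1$.

Take $z=e^{ih}$ with $h=3\pi/2n$, and put $f(x)=\log|1-e^{ix}|$. The function $f$ increases on $(0,\pi]$, and then decreases by a total of $\frac12\log 2$ on $[\pi,3\pi/2]$. Comparing the Riemann sum with the integral, we get
\[ \sum_{j=1}^nf(jh)\geq\frac1h\int_0^{3\pi/2}f(x)\,dx-\frac{\log 2}{2}.\]
The Fourier series $f(x)=-\sum_{j\geq 1}\cos(jx)/j$ shows that the integral is $1-3^{-2}+5^{-2}-\cdots$. So the right side is $\gamma n-\frac12\log 2$, which proves the lower bound.

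(2) Let $c_n=a_n/n!$. Then $c_0=1$, and for $n\geq 1$,
\[ c_n=\sum_{m=1}^n\frac1{m!}\sum_{j_1+\dots+j_m=n-m}\ \prod_{i=1}^mi^{j_i}c_{j_i}.\]
Define $b_n$ by the same recursion without the factors $i^{j_i}$. Its generating function satisfies $B=e^{tB}$, so $b_n=(n+1)^{n-1}/n!$ by Lagrange inversion. Every positive integer $m$ satisfies $m\leq 3^{m/3}$, and hence
\[ \prod_{i=1}^mi^{j_i}\,3^{j_i^2/6}\leq 3^{(2m(n-m)+(n-m)^2)/6}\leq 3^{n^2/6}.\]
By induction $c_n\leq 3^{n^2/6}b_n$. So the conjectured rank is at most $2^n(n+1)^{n-1}3^{n^2/6}$. This is less than the lower bound in part (1) as soon as
\[ \Bigl(\gamma-\frac{\log 3}{6}\Bigr)n>\log\bigl(2\sqrt2\,(n+1)\bigr).\]
The coefficient on the left exceeds $0.0112$. At $n=700$ the left side exceeds $7.8$ and the right side is less than $7.6$, and from there on the left side grows faster.

(3) By Proposition~\ref{collapse}, the common dimension is that of $H^{s,r,\lambda}(n;\Q)$. Computing a given rational Betti number of the clique complex of a given graph is $\#\mathrm{P}$-hard; see Theorem 1 of~\cite{SL} or Theorem 4 of~\cite{CK}. Theorem~\ref{universality}, applied to the complementary graph, reduces that problem to ours in polynomial time.
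\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm B}]
By Theorem~\ref{universality} and Proposition~\ref{moore}, there is a constant $C_1$ with the following property. For each $m\geq 2$ and each height $a\geq C_1\log m$, there is a degree $(s,r,\lambda)$ such that, for $a$-large fields $k$,
\begin{equation}\label{detect}
H^{s,r,\lambda}(a;k)\neq 0\quad\text{if and only if}\quad m=0\text{ in }k.
\end{equation}
Put $c=1/(200C_1)$. Part (1) follows from~\eqref{detect} with $a=n$, and Proposition~\ref{collapse}.

For part (2), let $a=\lfloor n/100\rfloor$ and $b=n-a$. For large $n$ we have $a\geq C_1\log p$. Applying~\eqref{detect} with $m=p$ to the fields $\F_p$ and $\Q$ gives $R_a(p)>R_a$. By Corollary~\ref{product} and Theorem~\ref{thm C},
\[ R_n(p)-R_n\geq R_a(p)R_b(p)-R_aR_b\geq R_b\geq 2^{-b/2}e^{\gamma b^2}.\]
Since $0.99^2\gamma>0.19$, this exceeds $e^{0.19n^2}$ for large $n$.

For part (3), regard the differential of $\K(n)$ as a square integer matrix of size $2^{n^2}$. The absolute values of the entries in each column sum to at most $n^3$. So a nonzero minor $\Delta$ of maximal size satisfies $\log|\Delta|\leq 3\cdot 2^{n^2}\log n$. Every prime $p>n^3$ which does not divide $\Delta$ has $R_n(p)=R_n$. By Chebyshev's estimates, the logarithm of the product of the primes between $n^3$ and $e^{n^2}$ is at least a positive constant times $e^{n^2}$. For large $n$ this exceeds $\log|\Delta|$, so one of these primes does not divide $\Delta$.
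\end{proof}

Here is the translation into homotopy theory. Let $V$ be an $E(n)$-local spectrum with $E(n)_*V\cong E(n)_*/(p,v_1,\dots,v_{n-1})$ as a comodule. Such spectra exist whenever $2p>n^2+n$, by~\cite{SY}. If the Smith--Toda complex $V(n-1)$ exists, then $L_{K(n)}V(n-1)$ is one.

\begin{corollary}\label{smith-toda}
Let $p>n^3$.
\begin{enumerate}
\item In the situation of Theorem~\ref{thm A}, the group $\widetilde H^i(X;\F_p)$ is isomorphic to a direct summand of $\pi_{t_\lambda(p)-s_0-i}(V)$.
\item The total rank of $\pi_*(V)$ over one period of length $2(p^n-1)$ is $R_n(p)$. In particular, for large $n$ it exceeds its eventual value at every prime $p$ with $n^3<p\leq e^{cn}$.
\end{enumerate}
\end{corollary}
\begin{proof}
By change of rings, the $E(n)$-Adams spectral sequence for $V$ has $E_2^{s,t}=H^{s,t}(S(n))$, with $t$ read modulo $2(p^n-1)$ on the right. This vanishes unless $0\leq s\leq n^2$ and $2p-2$ divides $t$. Since $n^2<2p-2$, there are no differentials, and each stem contains at most one nonzero group. Now apply Theorems~\ref{thm A} and~\ref{thm B}.
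\end{proof}

We end with three questions which our arguments leave open.
\begin{itemize}
\item What is the least $n$ with $R_n\neq 2^na_n$? Given the calculation in~\cite{Sa16}, it lies between $5$ and $700$.
\item Does $n^{-2}\log R_n$ converge? Sudler~\cite{Su} showed that the maximum of $\prod_{j\leq n}|1-z^j|$ on the unit circle is $e^{(K+o(1))n}$, with $K=0.1986\ldots$. So the lower limit is at least $K$, and one may ask whether $K$ is the limit.
\item How large is the largest prime with $R_n(p)\neq R_n$? Theorem~\ref{thm B} and its proof place it between an exponential in $n$ and a double exponential in $n^2$.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{An} V. Angeltveit, \emph{The Smith--Toda complex $V(4)$ exists for $p\geq 11$}, arXiv:2610.23215.

\bibitem{Ba} J. A. Barmak, \emph{Star clusters in independence complexes of graphs}, Adv. Math. 241 (2013), 33--57.

\bibitem{CO} W. Casselman and M. S. Osborne, \emph{The $\mathfrak{n}$-cohomology of representations with an infinitesimal character}, Compositio Math. 31 (1975), 219--227.

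\bibitem{CK} M. Crichigno and T. Kohler, \emph{Clique homology is $\mathrm{QMA}_1$-hard}, arXiv:2209.11793.

\bibitem{Cs} P. Csorba, \emph{Subdivision yields Alexander duality on independence complexes}, Electron. J. Combin. 16 (2009), no. 2, R11.

\bibitem{DS} C. Deninger and W. Singhof, \emph{On the cohomology of nilpotent Lie algebras}, Bull. Soc. Math. France 116 (1988), 3--14.

\bibitem{DH} E. S. Devinatz and M. J. Hopkins, \emph{Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups}, Topology 43 (2004), 1--47.

\bibitem{DL} A. Dotto and B. V. Le Hung, \emph{Cohomology of $p$-adic Chevalley groups}, arXiv:2507.13500.

\bibitem{En} A. Engstr\"om, \emph{Complexes of directed trees and independence complexes}, Discrete Math. 309 (2009), 3299--3309.

\bibitem{Gr} J. A. Green, \emph{Polynomial representations of $GL_n$}, Lecture Notes in Math. 830, Springer, 1980.

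\bibitem{Hu} J. E. Humphreys, \emph{Introduction to Lie algebras and representation theory}, Graduate Texts in Math. 9, Springer, 1972.

\bibitem{KS} M. B. Kang and A. Salch, \emph{The mod $p$ cohomology of the Morava stabilizer group at large primes}, arXiv:2410.24171.

\bibitem{Ko} B. Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. 74 (1961), 329--387.

\bibitem{LV} L. Lampret and A. Vavpeti\v{c}, \emph{Torsion table for the Lie algebra $\mathfrak{nil}_n$}, arXiv:1708.02783.

\bibitem{Ok} K. Okura, \emph{Simple homotopy types of independence complexes of graphs involving grid graphs}, arXiv:1908.09356.

\bibitem{OA} OpenAI, \emph{Finite Smith--Toda complexes at varying primes}, preprint, 2026, github.com/openai/math.

\bibitem{Ra77} D. C. Ravenel, \emph{The cohomology of the Morava stabilizer algebras}, Math. Z. 152 (1977), 287--297.

\bibitem{Ra86} D. C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.

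\bibitem{Sa16} A. Salch, \emph{The cohomology of the height four Morava stabilizer group at large primes}, arXiv preprint, 2016.

\bibitem{Sa23} A. Salch, \emph{Ravenel's May spectral sequence collapses immediately at large primes}, arXiv:2312.17185.

\bibitem{SL} A. Schmidhuber and S. Lloyd, \emph{Complexity-theoretic limitations on quantum algorithms for topological data analysis}, arXiv:2209.14286.

\bibitem{SS} D. Scott and P. Suppes, \emph{Foundational aspects of theories of measurement}, J. Symbolic Logic 23 (1958), 113--128.

\bibitem{SY} K. Shimomura and Z. Yosimura, \emph{$BP$-Hopf module spectrum and $BP_*$-Adams spectral sequence}, Publ. Res. Inst. Math. Sci. 22 (1986), 925--947.

\bibitem{Su} C. Sudler, Jr., \emph{An estimate for a restricted partition function}, Quart. J. Math. Oxford 15 (1964), 1--10.

\bibitem{Wi} G. Williamson, \emph{Schubert calculus and torsion explosion}, J. Amer. Math. Soc. 30 (2017), 1023--1046.

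\end{thebibliography}
\end{document}
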